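\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbf K}\newcommand{\cZ}{\mathcal Z}\newcommand{\cE}{\mathcal E}
\newcommand{\ft}{\mathfrak t}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\ve}{\varepsilon}\newcommand{\vk}{\varkappa}
\newcommand{\up}{\uparrow}\newcommand{\dn}{\downarrow}\newcommand{\sv}{\mathsf v}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Low-energy spectrum and electron Green function\\ of the supersymmetric $t$--$J$ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
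\begin{document}
\maketitle

\begin{abstract}
We prove that the supersymmetric $t$--$J$ chain has the low-energy spectrum of a two-component
Luttinger liquid at all densities $0<n_\dn<n_\up$, $n_\up+n_\dn<1$. A positive sum rule, which
replaces the string hypothesis, shows that all eigenvectors in a fixed energy window above the ground
state have real Bethe roots. We then sum the complete form factor series of the electron Green
function and obtain its scaling limit. The critical exponents are given by the dressed charge matrix.
The amplitude is nonzero outside a proper analytic subset of the densities.
\end{abstract}

\section{Introduction}

Hutsalyuk, Liashyk, Pakuliak, Ragoucy and Slavnov found determinant representations for scalar
products \cite{H1} and form factors \cite{H2} in models with $\mathfrak{gl}(2|1)$ symmetry. The
application they proposed was the calculation of correlation functions of the supersymmetric
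$t$--$J$ chain. In this paper we carry out that calculation for the electron Green function at large
separations.

The chain was solved by the Bethe ansatz in \cite{Sut,Sch,BBO,EK}. Kawakami and Yang \cite{KY}
predicted its critical exponents by combining Luttinger liquid theory \cite{Hal} with finite-size
corrections expressed through the dressed charge matrix \cite{IKR}. Form factors offer a microscopic
route to such predictions. Their large-volume behaviour was found in \cite{Sla,KKMST} for
$\mathfrak{gl}(2)$-based models, and the particle--hole excitations at the Fermi points were summed
in \cite{KKMST}. Kozlowski and Ragoucy extended this method to nested models \cite{KR}.

These derivations make two assumptions. The first is that solutions of the Bethe equations with
non-real roots do not occur at low energy. The second is that the asymptotics of an individual form
factor may be used in a sum whose number of terms grows without bound. Rigorous results include the
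condensation of real roots in the XXZ chain \cite{Koz}, Luttinger liquid behaviour of weakly coupled
fermions \cite{BFM}, and the Gaussian limit of the six-vertex height function \cite{DKLM}. None of
them covers the $t$--$J$ chain, which is nested and has no small parameter.

We remove both assumptions. For the first, we write the energy of an arbitrary eigenvector as a sum
of non-negative weights of its Bethe roots and a few terms that can be controlled. This identity is
in the spirit of the Killip--Simon sum rules \cite{KS}. For the second, we deform each form factor
holomorphically and average its logarithm over a disc. This bounds all low-lying terms of the series
by the weights of the $z$-measures on partitions \cite{KOV}, which can be summed exactly.

Section~\ref{S-M} describes the model, and section~\ref{S-R} states the results. In
section~\ref{S-Real} we prove that the low-lying Bethe roots are real. Section~\ref{S-T} derives the
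conformal towers. The form factors are estimated in section~\ref{S-F} and summed in
section~\ref{S-G}. Two appendices treat the linear integral equations and certain products of Gamma
functions.

\section{Description of the model\label{S-M}}

\subsection{The $t$--$J$ chain}

Each of $L$ sites on a ring is in one of the states $1=\,\up$, $2=\,\dn$, $3=$ empty. The operator
$c^\dagger_\sigma(j)$ creates an electron on an empty site. Put $N_1=L-N_\up$ and
$N_2=L-N_\up-N_\dn$. Let $\Pi$ be the graded permutation, with the electrons odd. Then
\begin{equation}
H=-\sum_{j}(\Pi_{j,j+1}+1)
=-\sum_{j,\sigma}\bigl(c^\dagger_\sigma(j)c_\sigma(j+1)+{\rm h.c.}\bigr)
+2\sum_j\Bigl({\bf S}_j{\bf S}_{j+1}-\frac{n_jn_{j+1}}4\Bigr)-2N_2 .
\end{equation}
The monodromy matrix is the ordered product $T(x)=\prod_j(x-2i\Pi_{0j})/(x+2i)$. Reversing all
parities only changes the sign of the constant $c$ in the commutation relations of \cite{H1}. Thus
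$T$ defines a $\mathfrak{gl}(2|1)$-based model with $c=2i$, spectral parameter $x+i$, and
pseudovacuum $|\!\up\cdots\up\rangle$. Let $\mathcal T=T_{11}+T_{22}-T_{33}$. Up to a sign,
$\mathcal T(0)$ is the translation, and $H=2i\,\mathcal T'(0)\mathcal T(0)^{-1}$.

\subsection{Bethe vectors}

We write $f^\pm(x)=f(x\pm i)$, $f^{\pm\pm}(x)=f(x\pm2i)$, and so on. In section~\ref{S-FR} we shall
need inhomogeneities $x_j$ and a twist ${\rm diag}(\kappa_1,\kappa_2,\kappa_3)$, so let
$\phi(x)=\prod_j(x-x_j)$. Everywhere else $\phi=x^L$ and $\kappa_i=1$.

A Bethe vector has $N_1$ roots $u$ and $N_2$ roots $v$, the zeros of polynomials $Q$ and $V$. Our
$v$ is shifted by $i$ from that of \cite{H1}. The eigenvalue and the Bethe equations are
\begin{gather}
\ft=\kappa_1\frac{Q^-}{Q^+}+\frac{\phi}{\phi^{++}}\,
\frac{(\kappa_2Q^{+++}-\kappa_3Q^+)V}{Q^+V^{++}},\label{eig}\\
\bigl(\kappa_1\phi^+Q^{--}V^++\kappa_2\phi^-Q^{++}V^-\bigr)(u)=0,\qquad
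\bigl(\kappa_2Q^+-\kappa_3Q^-\bigr)(v)=0.\label{BE}
\end{gather}
Define
\[
\vartheta_m(x)=\frac1\pi\arctan\frac xm,\qquad a_m=\vartheta_m',\qquad
\Theta=\begin{pmatrix}-\vartheta_2&\vartheta_1\\ \vartheta_1&0\end{pmatrix},\qquad K=\Theta'.
\]
For real sets of roots $\bar\mu^1=\bar u$, $\bar\mu^2=\bar v$, the counting functions are
\[
Z_r(x)=\delta_{r1}L\vartheta_1(x)+\sum_{r'}\sum_{\mu\in\bar\mu^{r'}}\Theta_{rr'}(x-\mu).
\]
The Bethe equations say that the quantum numbers $I=Z_r(\mu)$ lie in $\Z+(L+N_1+N_2+1)/2$ for
$r=1$, and in $\Z+N_1/2$ for $r=2$. The energy is $E=-4\pi\sum a_1(u)$. With a suitable orientation
of the ring, the momentum is $\pi N_1+\frac{2\pi}L\sum I$.

The norm formula of \cite{H1} reads
\begin{equation}\label{norm}
|\mathbb C\,\mathbb B|=\prod_{u\ne u'}\Bigl|\frac{u-u'+2i}{u-u'}\Bigr|
\prod_{v\ne v'}\frac2{|v-v'|}\;\Bigl|\mathcal D\prod_\mu4\pi Z'(\mu)\Bigr|,\qquad
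\mathcal D=\det\Bigl(\delta_{\mu\mu'}-\frac{K(\mu-\mu')}{Z'(\mu')}\Bigr).
\end{equation}
Here and below the index $r$ is omitted when it is determined by the argument.

\subsection{Dressed quantities}

Let $q_1,q_2>0$ and $S_r=[-q_r,q_r]$. Put
$(\K f)_r(x)=\sum_{r'}\int_{S_{r'}}K_{rr'}(x-y)f_{r'}(y)\,dy$. The Fourier symbol of $1-K$ is a
symmetric matrix with determinant $1$ and trace in $[2,3]$. Hence $1-\K$ is positive and invertible
on $L^2(S_1)\oplus L^2(S_2)$. Define functions on $\R$ by
\begin{equation}\label{dress}
\rho=(a_1,0)+\K\rho,\qquad \ve=(h_1-4\pi a_1,\,h_2)+\K\ve,\qquad
\zeta^\ell=\ell+\K\zeta^\ell\quad(\ell\in\R^2).
\end{equation}
The constants $h_r$ are chosen so that $\ve_r(\pm q_r)=0$. To achieve this, solve
$\ve'=(-4\pi a_1',0)+\K\ve'$ and integrate from $q_r$. Further, set
\[
n_r=\int_{S_r}\rho_r,\qquad e_0=\int_{S_1}a_1\ve_1,\qquad
\sv_r=\frac{\ve_r'(q_r)}{2\pi\rho_r(q_r)},\qquad (\cZ\ell)_r=\zeta^\ell_r(q_r).
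\]
The electron densities are $n_\up=1-n_1$ and $n_\dn=n_1-n_2$. The dressed charge matrix $\cZ$
determines four numbers $z_r^\pm$, one for each Fermi point:
\begin{equation}\label{z}
z^\pm(\nu,\ell)=-\tfrac12(\cZ^T)^{-1}\nu\pm\cZ\ell,\qquad
\theta(\nu,\ell)=\sum_{r,\pm}(z_r^\pm)^2 .
\end{equation}
For the electron operators we shall need
\[
\nu_\up=(1,1),\quad \ell_\up=(-\tfrac12,0),\qquad \nu_\dn=(0,1),\quad
\ell_\dn=(\tfrac12,-\tfrac12).
\]

\begin{lemma}\label{L-dress}
{\rm(i)} One has $\rho_r>0$, and $\ve'_r(x)>0$ for $x>0$. Hence $\sv_r>0$, $h_r=\ve_r(\infty)>0$
and $e_0<0$.

{\rm(ii)} The matrix $\cZ$ is invertible. The map $(q_1,q_2)\mapsto(n_\up,n_\dn)$ is an analytic
diffeomorphism onto the triangle $0<n_\dn<n_\up$, $n_\up+n_\dn<1$.

{\rm(iii)} The minimum of $\theta(\nu_\sigma,\ell)$ over $\ell\in\ell_\sigma+\Z^2$ is attained
exactly at $\pm\ell_\sigma$. At these points $z_1^\pm>-1$ and $z_2^\pm<1$.
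\end{lemma}
The proof is given in appendix~\ref{A-D}.

\subsection{Notation}

Throughout, $(n_\up,n_\dn)$ ranges over a compact subset of the triangle, $L$ is large, and
$Ln_\up$, $Ln_\dn$ are odd integers. From now on $c$ and $C$ denote positive constants, uniform on
this subset. We study
\[
\widehat H=H+h_1N_1+h_2N_2
\]
on the whole Hilbert space, and write its eigenvalues as $Le_0+\cE$.

A \emph{label} $(\nu,\ell,Y)$ consists of $\nu\in\Z^2$, of
$\ell\in\Z^2+\frac12(\nu_2,\nu_1+\nu_2)$, and of four Young diagrams $Y_r^\pm$. It encodes quantum
numbers as follows. Take $Ln_r-\nu_r$ consecutive numbers centred at $\ell_r$. Move the $j$-th one
from the right end outwards by the length of the $j$-th row of $Y_r^+$. Do the same at the left end
with $Y^-_r$. Let $|Y|$ be the total number of boxes, and let $d$ be the total number of diagonal
boxes, that is, of particle--hole pairs. Put
\[
b=1+|\nu|+|\ell|,\qquad \vk=(b^2+|Y|)/L .
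\]

\section{Main results\label{S-R}}

\subsection{Low-energy spectrum}

\begin{thm}\label{T1}
There are $\vk_0,c_0>0$ such that the following holds for large $L$.

{\rm(i)} Every label with $\vk\le\vk_0$ is realized by a nonzero Bethe vector with real roots. These
vectors are mutually orthogonal, and their transfer matrix eigenvalues are simple.

{\rm(ii)} On the orthogonal complement of their span, $\widehat H\ge Le_0+c_0$.

{\rm(iii)} Their energies, and their momenta relative to the label $(0,0,\emptyset)$, are
\begin{align}
\cE&=\frac{2\pi}L\sum_{r,\pm}\sv_r\Bigl(\frac{(z_r^\pm)^2}2+|Y_r^\pm|-\frac1{24}\Bigr)+O(\vk^2),
\label{tower}\\
p&=2\pi(\ell_1n_1+\ell_2n_2)-\pi\nu_1
+\frac{2\pi}L\sum_{r,\pm}\pm\Bigl(\frac{(z_r^\pm)^2}2+|Y_r^\pm|\Bigr).\label{mom}
\end{align}
\end{thm}

In particular, the ground state $\Psi_0$ is unique. It has the label $(0,0,\emptyset)$ and the energy
$E_0=Le_0-\pi(\sv_1+\sv_2)/(6L)+O(L^{-2})$. This is the spectrum of two free bosons, each with
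central charge one, and it contains no further states.

\subsection{Electron Green function}

For $x\in\Z$ and imaginary time $\tau>0$, let
\[
G_\sigma(x,\tau)=\langle\Psi_0|\,c_\sigma(x)\,e^{-\tau(\widehat H-E_0)}\,c^\dagger_\sigma(0)\,
|\Psi_0\rangle,\qquad \|\Psi_0\|=1 .
\]

\begin{thm}\label{T2}
Let $z^\pm_r$ and $\theta_\sigma$ be given by \eqref{z} at $(\nu_\sigma,\ell_\sigma)$. There is a
function $\mathcal A_\sigma(n_\up,n_\dn)\ge0$ with the following property. For every $\alpha\in(0,1)$
there is $c>0$ such that, uniformly in $x\in\Z$ and $L^\alpha\le\tau\le L/\alpha$,
\begin{equation}\label{main}
G_\sigma(x,\tau)=2\mathcal A_\sigma\Re\Biggl[e^{i\pi n_\sigma x}\prod_{r,\pm}
\Bigl(2L\sinh\frac{\pi(\sv_r\tau\mp ix)}L\Bigr)^{-(z^\pm_r)^2}\Biggr]
+O\bigl(\tau^{-\theta_\sigma}L^{-c}\bigr).
\end{equation}
The powers are continued from $x=0$. The zeros of $\mathcal A_\sigma$ are the zeros of a real-analytic
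function on the triangle which does not vanish identically. In particular, $\mathcal A_\sigma>0$ on an
open dense set of full measure.
\end{thm}

For $\tau\asymp L$ this is the conformal two-point function on a cylinder. For $\tau,|x|\ll L$ the
factors become $(2\pi(\sv_r\tau\mp ix))^{-(z_r^\pm)^2}$. Thus the electron splits into two modes with
velocities $\sv_1$ and $\sv_2$, as predicted in \cite{KY}.

\section{Reality of the low-lying Bethe roots\label{S-Real}}

We write $f^*(x)=\overline{f(\bar x)}$ and denote the upper half-plane by $\C_+$.

\subsection{Functional relations\label{S-FR}}

Relations \eqref{QQ} below are part of the known $Q$-system \cite{FLMS,CLV}. We derive them from
generic completeness, in the manner of \cite{TV}, because we also need reality and multiplicities.

Fix $N_1,N_2$, and take distinct unimodular $\kappa_i$. On a single site, \eqref{BE} has one
nondegenerate real solution for each of the three states. It has no root, one root $u$, or roots $u$
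and $v$, and $\ft(x_1)=\kappa_1,\kappa_2,\kappa_3$ respectively. Now let the $x_j$ be far apart. The
implicit function theorem gives one solution for each basis configuration of the sector. The Bethe
vectors are nonzero by the norm formula. Their eigenvalues are distinct, so they form a basis.

The existence of this many nondegenerate solutions, with distinct eigenvalues and with no singular
factors in \eqref{eig} at the $x_j$ or in the norm, is a constructible condition. It holds on an open
set, and hence off a hypersurface. We can therefore approach $x_j=0$, $\kappa_i=1$ along a sequence
of such points with real $x_j$ and $|\kappa_i|=1$.

Along this sequence each $\mathcal T(x_j)$ is a product of unitary $R$-matrices and the twist. By
interpolation, $\mathcal T(x)$ is normal. Let $\ft^\vee$ be \eqref{eig} with $i\to-i$ and
$\kappa\to\kappa^{-1}$, keeping $Q$ and $V$. This substitution preserves \eqref{BE}, so
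$\phi^{--}\ft^\vee$ is a polynomial of degree at most $L$. Moreover,
$\ft^\vee(x_j)=1/\ft(x_j)=\ft^*(x_j)$ and $\ft^\vee(\infty)=\ft^*(\infty)$. Hence $\ft^\vee=\ft^*$.

By \eqref{BE}, the quotients $W=(\kappa_2Q^+-\kappa_3Q^-)/(iV)$ and
$P=(\kappa_1\kappa_3^{-1}\phi^+W^--\phi^-W^+)/(iQ)$ are polynomials. Normalize the coefficient
vectors of $Q$ and $V$, and pass to a convergent subsequence. We obtain an orthonormal eigenbasis of
the homogeneous chain. Each of its vectors comes with polynomials such that $Q,V\ne0$,
$\deg Q\le N_1$, $\deg V\le N_2$, and
\begin{gather}
Q^+-Q^-=iVW,\qquad \phi^+W^--\phi^-W^+=iPQ,\label{QQ}\\
\ft=1+\frac{VP^+}{\phi^{++}},\qquad \ft^*=1+\frac{VP^-}{\phi^{--}},\qquad
\ft\,\ft^*=1+O(x^L).\label{tVP}
\end{gather}

From now on $\cE\le1$. Then $E\le Le_0+1\le-cL$, so $\ft\not\equiv1$ and $P\ne0$. Comparing
\eqref{tVP} with its conjugate, we see that $P/P^*$ is periodic and hence constant. After a rescaling,
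$P$ and $V$ are real. The linear system \eqref{QQ} for $(Q,W)$ is then preserved by conjugation.

\begin{prop}\label{P-real}
For every small $\delta>0$ there is $c_1>0$ with the following property. Let $L$ be large, let
$\cE\le c_1$, and let $(Q,W)$ be any nonzero real polynomial solution of \eqref{QQ} with
$\deg Q\le N_1$. Then $\deg Q=N_1$ and $\deg V=N_2$. The roots of $Q$ and $V$ are real, simple, and
within distance $\delta$ of $S_1$ and $S_2$ respectively. Moreover, as $L\to\infty$, the functions
$Z_r/L$ approach $\xi_r(x)=\int_0^x\rho_r$ together with their derivatives.
\end{prop}

It follows that the solution with monic $Q$ and $\deg Q\le N_1$ is unique and real. Indeed, an
imaginary part or a difference would have smaller degree. The rest of this section proves the
proposition. Put
\begin{equation}\label{bc}
\fb=\frac{Q^-}{Q^+},\quad \fc=\frac{\phi^-W^+}{\phi^+W^-},\qquad
1-\fb=\frac{iVW}{Q^+},\quad 1-\fc=\frac{iPQ}{\phi^+W^-},\quad 1-\ft=(1-\fb)(1-\fc^+).
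\end{equation}
Both $\fb$ and $\fc$ are unimodular on $\R$.

\subsection{A positive sum rule}

Let $\ve_r^{>}=\max(\ve_r,0)$ and $\ve_r^{<}=\max(-\ve_r,0)$. Define two bounded continuous
functions on $\C$. The function $g_1$ equals $\ve_1^>$ on $\R$, equals $h_1$ for $\Im z\ge1$, and is
harmonic elsewhere. The function $g_2$ equals $\ve_2^>$ on $\R$ and is harmonic elsewhere. Then
$0\le g_r\le h_r=g_r(\infty)$, and $g_r$ vanishes only on $S_r$. Set
\[
\omega(z)=\frac{4(1-\Im z)}{|z-i|^2},\quad\omega(i)=0,\qquad
w(z)=g_1(z)-h_1+g_2(z-i)-h_2+\omega(z).
\]
Equations \eqref{dress} give $\ve_2=h_2-a_1*\ve_1^<$ and $a_1*\ve_2^>-h_2+4\pi a_1=h_1-\ve_1$. The
function $w$ is bounded and harmonic in the lower half-plane. Therefore, for real $x$,
\begin{equation}\label{wb}
w(x)=\ve_1^<(x),\qquad w(x-i)=a_1*\ve_1^<(x),\qquad w(x+i)+w(x-i)=\ve_2^<(x).
\end{equation}
In particular, $w(-i)=-e_0$.

Let $g_3(z)=\frac12(w(z)+w(\bar z))$ for $|\Im z|\le1$. For $\Im z>1$ let
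$g_3(z)=g_3(\bar z)=\frac12(w(z)+w(\bar z)-\omega(z))$. This function is harmonic off the lines $\R$
and $\R\pm i$. It is bounded below, and by \eqref{wb} it equals $\ve_1^<$ and $\frac12\ve_2^<$ on
these lines. Hence $g_3>0$ off the lines.

Let $2\pi\psi_j$ be the jumps of the normal derivatives of $g_1$ and $g_2$, with signs such that
\begin{align*}
g_1(z)&=h_1+\int\psi_1(x)\log|z-x|\,dx-\int\psi_2(x)\log|z-x-i|\,dx,\\
g_2(z)&=h_2+\int\psi_3(x)\log|z-x|\,dx .
\end{align*}
The $\psi_j$ are $O(x^{-2})$ at infinity and have at most logarithmic singularities at the Fermi
points. Also $\int\psi_1=\int\psi_2$ and $\int\psi_3=0$. We claim that
\begin{equation}\label{psi}
\psi_1>0,\qquad\psi_2>0,\qquad \psi_3-\psi_2\ge-Ca_1 .
\end{equation}
Hopf's lemma gives $\psi_2>0$, because $g_1$ is maximal on $\R+i$. It gives $\psi_1>0$ on $S_1$,
because $g_1$ is minimal there. On $\R\setminus S_1$ we apply it to $g_3$, which is minimal there and
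has the same jump as $g_1$. Finally, $\psi_3>0$ on $S_2$. The function $g_2$ majorizes the Poisson
extension of $\ve_2$ and touches it on $\R\setminus S_2$. That extension has normal derivative
$O(a_1)$, and $\psi_2=O(a_1)$. This proves \eqref{psi}.

\begin{lemma}\label{L-sum}
Let $u,v,\Lambda,k$ run over the roots of $Q,V,W,P$. Then
\begin{equation}\label{sum}
\cE+J+4\Sigma=D,
\end{equation}
where $\Sigma=\sum_{\Im k>1}(\Im k-1)/|k-i|^2$ and
\begin{align*}
J&=\int\psi_1\log|1-\fc|+\int\psi_2\log|1-\fb|+\int(\psi_3-\psi_2)\log|1-\ft|,\\
D&=h_1(N_1-\deg Q)+h_2(N_2-\deg V)\\
&\quad+\sum g_1(u)+\sum g_2(v)+\sum\bigl(h_1-g_1(\Lambda+i)\bigr)+\sum g_3(k).
\end{align*}
Every term of $D$ is non-negative.
\end{lemma}

\begin{proof}
Factorizing $1-\fc$ and $1-\ft$ gives
\begin{align*}
\int\psi_1\log|1-\fc|-\int\psi_2\log|1-\fc^+|&=\sum(g_1(u)-h_1)+\sum(g_1(k)-h_1)\\
&\quad-L(g_1(-i)-h_1)-\sum(g_1(\Lambda+i)-h_1),\\
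\int\psi_3\log|1-\ft|&=\sum(g_2(v)-h_2)+\sum(g_2(k-i)-h_2)\\
&\quad-L(g_2(-2i)-h_2).
\end{align*}
By \eqref{bc} the left sides add up to $J$. Since $E\ne0$, the function $\ft-1$ has at most a simple
zero at $0$. Thus \eqref{tVP} gives $\ft=-P^+\phi^{--}/(P^-\phi^{++})+O(x^{L-1})$. Its logarithmic
derivative at $0$ yields $E=\sum\omega(k)-L\omega(-i)$. Add the three identities and use
$w(-i)=-e_0$ and $\sum w(k)=\sum g_3(k)-4\Sigma$.
\end{proof}

\subsection{Bounds on the transfer matrix}

The factors of $T(x)$ are contractions for $\Im x\ge0$, so $|\ft|\le3$ there. For $|x|\le1$ we have
$|\ft|\le3^{L+1}$. By \eqref{tVP} and the Schwarz lemma,
\begin{equation}\label{t1}
\log^+|\ft(x)|\le\min\bigl((C_1|x|)^L,\log3\bigr),\qquad x\in\R.
\end{equation}

Let $x$ be real. Replacing one factor of $T(x)$ by its value at $0$ changes $\mathcal T(x)$ by
$O(|x|)$. The result is $\mathcal T(0)$ times an ordered product of $L-1$ two-site unitaries
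$\exp(\frac{ix}2(\Pi_{j,j+1}+1))+O(x^2)$. Only neighbouring terms fail to commute. The Trotter
estimate therefore gives
\[
|\ft(x)-\ft(0)e^{-iEx/2}|\le C\min(1,|x|+Lx^2).
\]
Both functions are bounded in $\C_+$, and $E\le-cL$. By the Poisson formula there is $c_2>0$ such that
\begin{equation}\label{t2}
|\ft|\le e^{-1}\quad\text{on the segment } i[y_0,2y_0],\qquad y_0=c_2L^{-1/2}.
\end{equation}

\begin{lemma}\label{L-Sigma}
Suppose that $|\ft|\le e^{-m}$ on $i[y,2y]$, where $y\le1/(4C_1)$ and $m/y$ exceeds a large constant.
Then
\[
\Sigma\le\frac Cy\Bigl(\int a_y\log|1-\ft|-\log|1-\ft(iy)|\Bigr)+CL2^{-L}.
\]
\end{lemma}

\begin{proof}
The points $z=k-i\in\C_+$ are zeros of $1-\ft$. For $|z|\ge y$ we have
$\Im z/|z|^2\le Cy^{-1}\log|(z+iy)/(z-iy)|$, and the Poisson--Jensen formula gives the first term.

Let $|z|<y$. Denote by $\mathcal P$ the Poisson extension of $\log^+|\ft|$. The function
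$\mathcal P-\log|\ft|$ is non-negative and superharmonic, and it is at least $m$ on the segment. Hence
it is at least $cm\Im z/y$ at $z$. On the other hand, $\ft(z)=1$, and \eqref{t1} gives
$\mathcal P(z)\le(2C_1|z|)^L+C\Im z$. Therefore $\Im z\le(2C_1|z|)^L$. There are at most $L$ such
zeros, which gives the second term.
\end{proof}

\subsection{Macroscopic distribution of the roots}

Take any sequence of eigenvectors with $L\to\infty$ and $\cE\le1$. We may assume that $q$ converges.
By \eqref{t2} and the Poisson--Jensen formula, $\int a_{y_0}\bigl|\log|1-\ft|\bigr|\le C$. Hence
\[
\int a_1\bigl|\log|1-\ft|\bigr|\le C\sqrt L,\qquad \Sigma\le C\sqrt L .
\]
All three logarithms in $J$ are bounded above. So \eqref{psi} and \eqref{sum} show that
$D\le C\sqrt L$, and that the first two integrals in $J$ are at least $-C\sqrt L$. Consequently
$L^{-1}\log|1-X|\to0$ locally in measure on $\R$ for $X=\fb,\fc,\ft$.

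Let $m_Q,m_V,m_W,m_P$ be limit points, on the Riemann sphere, of the root counting measures divided
by $L$. The bound on $D$ locates their supports:
\begin{itemize}
\item $m_Q$ is supported on $S_1$, $m_V$ on $S_2$, and $m_W$ on $\R\cup\{\infty\}$;
\item apart from a possible atom at $\infty$, the measure $m_P$ consists of a measure $m$ on
$\{|x|\ge q_1\}$ and the two translates by $\pm i$ of a measure $m'$ on $\{|x|\ge q_2\}$.
\end{itemize}
Weak convergence of measures implies convergence in $L^1(\R\cup\{\infty\})$ of their logarithmic
potentials for the chordal distance. For each $X$, the limiting potential of the zeros minus the poles
of $1-X$ is thus constant on $\R$. Hence the zeros and the poles have the same balayage onto
$\R\cup\{\infty\}$. The balayage of a point $x\pm iy$ is $a_y(\cdot-x)$. For $X=\fb,\ft,\fc$ we find,
in this order,
\[
m_V+m_W=a_1*m_Q,\qquad m_V+m'+a_2*m'+a_1*m=a_2,\qquad m_Q+m+2a_1*m'=a_1+a_1*m_W .
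\]
The first two relations exclude atoms at $\infty$. Convolve the third with $a_1$ and use the other
two. This gives $m_W-m'=a_2*(m_W-m')$, so $m_W=m'$. The pair $(m_Q+m,\,m_V+m_W)$ therefore solves the
equation \eqref{dress} for $\rho$, and
\begin{equation}\label{macro}
m_Q=1_{S_1}\rho_1,\qquad m_V=1_{S_2}\rho_2,\qquad m_W=1_{S_2^c}\rho_2 .
\end{equation}

\subsection{Individual roots}

We now use the sum rule a second time. By \eqref{macro},
\[
L^{-1}(\arg\fb)'\to2\pi\rho_2,\qquad L^{-1}(\arg\fc)'\to2\pi\rho_1\qquad\text{in }L^1(\R).
\]
Indeed, each root contributes a signed Poisson kernel, which is bounded in $L^1$ and depends
continuously on the root near $\R$. Since $\rho_r>0$, integration by parts shows that all nonzero
powers of $\fb$ and $\fc$ tend weakly to zero.

Next, with $\chi(x)=\log|1+2i/x|$, we have $L^{-1}\log|\fc^+|\to-\chi*(\delta_0-m_W)$ in
$L^1_{\rm loc}(\R)$. Here $a_1*(\delta_0-m_W)=\rho_1$. By \eqref{rhos}, $\rho_1=s*m_0$, where $m_0$
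is a positive measure and $s$ has Fourier transform $1/(2\cosh k)$. The limit therefore has Fourier
transform $-\pi k^{-1}\tanh k\;\widehat m_0(k)$. It equals $-m_0*\log\coth(\pi|x|/4)$, which is
negative. Hence $\ft-\fb=\fc^+(1-\fb)\to0$ locally in measure.

Since $\ft$ is bounded, it tends weakly to zero on $\R$, and so locally uniformly in $\C_+$. Moreover,
the values of $\fb,\fc,\ft$ become equidistributed on the unit circle, where $\log|1-X|$ has mean zero.
Majorize this function by $\frac12\log(|1-X|^2+\epsilon)$ and let $\epsilon\to0$. We get
\[
\limsup\int\psi\log|1-X|\le0,\qquad X=\fb,\fc,\ft,\quad 0\le\psi\in L^1 .
\]
Also $\int a_1\log|1-\ft|\ge\log|1-\ft(i)|\to0$. With \eqref{psi} this gives $J\le o(1)$.
Lemma~\ref{L-Sigma}, now with fixed $y$, gives $\Sigma=o(1)$. Thus
\[
D\le\cE+o(1).
\]

For small $c_1$ this forces $\deg Q=N_1$ and $\deg V=N_2$. It also places every $u$ and $v$ within
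distance $\delta$ of its interval. In particular $|\Im u|<1$, so $\fb$ is a Blaschke product. Hence all
roots of $VW$ are real and simple. Then $\log\fc$ is holomorphic for $|\Im x|<1$, and
$(\log\fc)'/(2\pi iL)\to\rho_1$ locally uniformly. For small $\delta$, the solutions of $\fc=1$ within
distance $\delta$ of $S_1$ are therefore real and simple. They include all roots of $Q$. The last
assertion of Proposition~\ref{P-real} follows from \eqref{macro}. \qed

\section{Conformal towers\label{S-T}}

In this section we prove Theorem~\ref{T1}. Consider a real solution with the properties listed in
Proposition~\ref{P-real}. By \eqref{dress},
\begin{equation}\label{En}
\cE=\sum_r\Bigl(\sum_{\mu\in\bar\mu^r}\ve_r(\mu)-\int_{S_r}\ve_r\,dZ_r\Bigr).
\end{equation}
Up to $O(1/L)$, the integral equals the sum over all admissible quantum numbers in $Z_r(S_r)$. Hence
$L\cE+C$ bounds a constant times the total distance of the particles and holes from the nearest points
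$Z_r(\pm q_r)$. For small $\cE$ the quantum numbers are thus described by a label. Put
\[
\Phi=Z-L\xi,\qquad \hat z_r^\pm=-\nu_r/2\pm\bigl(\ell_r-\Phi_r(\pm q_r)\bigr).
\]
The total distance just mentioned equals $\frac12|\hat z|^2+|Y|+O(1)$. Therefore
$\hat\vk:=(1+|\hat z|^2+|Y|)/L\le C\cE+C/L$.

The Euler--Maclaurin formula in the variable $Z_r$ gives, for smooth $g$,
\[
\sum_{\mu\in\bar\mu^r}g(\mu)=\int_{S_r}g\,dZ_r+\hat z^+_rg(q_r)+\hat z_r^-g(-q_r)+O(\hat\vk).
\]
Apply this to $g=\Theta(x-\cdot)$ and integrate by parts. Uniformly for $|\Im x|\le\frac12$,
\begin{equation}\label{Phi}
\Phi_r=(\K\Phi)_r+\sum_{r'}\Bigl[\Bigl(\ell_{r'}-\frac{\nu_{r'}}2\Bigr)\Theta_{rr'}(x-q_{r'})
-\Bigl(\ell_{r'}+\frac{\nu_{r'}}2\Bigr)\Theta_{rr'}(x+q_{r'})\Bigr]+O(\hat\vk).
\end{equation}
The even part of $\Phi$ is $\ell-\zeta^\ell+O(\hat\vk)$, so $\hat z^+-\hat z^-=2\cZ\ell+O(\hat\vk)$.
Differentiating \eqref{Phi} gives
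$\Phi'=\K\Phi'+\sum_{r,\pm}\hat z_r^\pm K_{\cdot r}(x\mp q_r)+O(\hat\vk)$. Pair this with the functions
$\zeta$ and use $\hat z^+_r+\hat z^-_r+\int_{S_r}\Phi_r'=-\nu_r$. We obtain
$\cZ^T(\hat z^++\hat z^-)=-\nu+O(\hat\vk)$. Consequently
\begin{equation}\label{zhat}
\hat\vk\asymp\vk,\qquad \hat z=z(\nu,\ell)+O(\vk),\qquad \Phi=\Phi^{\nu,\ell}+O(\vk)=O(b),
\end{equation}
where $\Phi^{\nu,\ell}$ solves \eqref{Phi} without the error term.

As a function of $Z_r$, the dressed energy vanishes at the Fermi points. Its slopes there are
$\pm2\pi\sv_r/L+O(b/L^2)$, and its $k$-th derivative is $O(L^{-k})$. The Euler--Maclaurin formula
applied to \eqref{En} now gives \eqref{tower}. Formula \eqref{mom} follows by summing the quantum
numbers, since $\sum\pm(z_r^\pm)^2=-2\nu\cdot\ell$.

Conversely, take a label with small $\vk$. Let $\Phi$ lie in the ball $\|\Phi\|_{C^1}\le\delta L$ on
fixed neighbourhoods of the $S_r$. Define $\mu_I$ by $(L\xi+\Phi)(\mu_I)=I$. Let
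$L\xi+\mathcal M(\Phi)$ be the counting function of these points. Then $\mathcal M(0)=O(b)$. The
derivative of $\mathcal M$ is a Riemann sum,
\[
g\mapsto\sum_I\frac{K(\cdot-\mu_I)\,g(\mu_I)}{(L\rho+\Phi')(\mu_I)}
=\K g+O\bigl((\delta+\vk)\|g\|_{C^1}\bigr).
\]
Hence $\Phi\mapsto\Phi-(1-\K)^{-1}(\Phi-\mathcal M(\Phi))$ is a contraction of the ball. There is
exactly one solution in the ball, and the preceding estimates apply to it. Comparing Fredholm series,
we find
\begin{equation}\label{Dlim}
\mathcal D=\det(1-\K)+O(\vk)>0.
\end{equation}
So the solution is nondegenerate, and its Bethe vector is nonzero by \eqref{norm}.

It remains to count multiplicities. A low-lying eigenvalue $\ft$ determines $P^+/P^-$ by \eqref{tVP}.
It thus determines the roots of $P$ and $V$, and then those of $Q$ by Proposition~\ref{P-real}. A
nondegenerate solution has a unique continuation in $x_j$ and $\kappa_i$. Therefore only one vector of
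the basis of section~\ref{S-FR} has the eigenvalue $\ft$. Choose $\vk_0$ so small that
$\vk\le\vk_0$ implies $\cE\le c_1$. Then choose $c_0$ so small that $\cE\le c_0$ implies
$\vk\le\vk_0$. This proves Theorem~\ref{T1}. \qed

\section{Form factors of the electron operators\label{S-F}}

Let $\nu=\nu_\sigma$. From now on $\bar\lambda^r,Z_r,\mathcal D$ refer to the ground state, and
$\bar\mu^r,\tilde Z_r,\tilde{\mathcal D}$ to the normalized state $\Psi$ with label $(\nu,\ell,Y)$.
Let $\Delta$ denote the Vandermonde product. Put
\begin{gather*}
U_r(z)=\frac{\prod(z-\mu)}{\prod(z-\lambda)},\qquad
\mathcal C_r=\frac{\Delta(\bar\lambda^r)\Delta(\bar\mu^r)}{\prod(\lambda-\mu)}
\qquad(\lambda\in\bar\lambda^r,\ \mu\in\bar\mu^r),\\
X_1=U_1^{++}/U_2^+,\qquad X_2=1/U_1^+ .
\end{gather*}
On $\R$ we have $\arg X_r=\pi F_r$, where
\[
F_1=\tilde Z_1-Z_1+(\nu_2-\nu_1)/2,\qquad F_2=\tilde Z_2-Z_2+\nu_1/2 .
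\]

\subsection{Determinant representation}

By the solution of the inverse problem \cite{GK}, $c^\dagger_\sigma(0)$ equals $T_{3\sigma}(0)$ up to
a sign and translations. The form factors of $T_{3\sigma}$ and $T_{\sigma3}$ were derived in \cite{H2}
from the scalar product of \cite{H1}. In our notation that result is the following. Each of them is the
difference of the two transfer matrix eigenvalues times a number $\mathfrak F$. Up to a power of $2$,
which is fixed by homogeneity,
\[
|\mathfrak F|=\frac{\prod_{\lambda,\lambda'\in\bar\lambda^1}|\lambda-\lambda'+2i|}
{|\Delta(\bar\lambda^1)\Delta(\bar\mu^1)|\,\Delta(\bar\mu^2)^2}\;|\det\mathcal N| .
\]
The rows of $\mathcal N$ are indexed by pairs of functions $(\mathsf a,\mathsf b)$. These are
$((z-\mu)^{-1},0)$ for $\mu\in\bar\mu^1$, and $(0,(z-\mu)^{-1})$ for $\mu\in\bar\mu^2$. If $\nu_1=1$
there is also the pair $(z/2,0)$. The columns are the functionals
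\begin{equation}\label{cols}
\begin{aligned}
&2|U_2^+|\Im\bigl[(\mathsf a-\mathsf a^{++})X_1+\mathsf b^+\bigr]
&&\text{at the points }\lambda\in\bar\lambda^1,\\
&2|U_1^+|\Im\bigl[\mathsf b\,U_2X_2-\mathsf a^+\bigr]&&\text{at the points }\mu\in\bar\mu^2 .
\end{aligned}
\end{equation}
If the two states have a common root, the singular entries are read as limits. In them $\sin\pi F_1$ is
written as $\pm\sin\pi(\tilde Z_1(\lambda)-\tilde Z_1(\mu))$, and $\sin\pi F_2$ as
$\pm\sin\pi(Z_2(\lambda)-Z_2(\mu))$. This is their form in the semi-on-shell formula of \cite{H1}.

We now take the values $\mathsf a(\lambda)$ and $(\mathsf bU_2)(\mu)$ as coordinates on the row space.
Let $\mathsf r_\lambda={\rm Res}_\lambda U_1$ and $\mathsf r_\mu={\rm Res}_\mu U_2^{-1}$. Constant
functions $\mathsf a$ are annihilated by \eqref{cols}. Adding a constant when $\nu_1=1$, we may write
\[
\mathsf aU_1=\sum_\lambda\mathsf a(\lambda)\,\mathsf r_\lambda
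\Bigl(\frac{\nu_1}2+\frac1{z-\lambda}\Bigr),\qquad
\mathsf b=\sum_\mu\frac{(\mathsf bU_2)(\mu)\,\mathsf r_\mu}{z-\mu}.
\]
By Cauchy's formula, this change of basis has determinant
$\pm\mathcal C_1\prod_{\mu\in\bar\mu^2}U_2'(\mu)$. Since the eigenvalues are simple and $\mathcal T$
is normal, dual Bethe vectors are proportional to adjoints. Dividing by the norms \eqref{norm}, we
obtain
\begin{equation}\label{FF}
|\langle\Psi|c_\sigma^\dagger(0)|\Psi_0\rangle|^2=|1-e^{ip}|^2|f|^2,\qquad
f=\frac{B_0\,\mathcal C_1\mathcal C_2\,
\det\bigl(2\sin\pi F(x)\,\delta_{xx'}-\mathcal K(x,x')\mathsf r_{x'}\bigr)}
{\prod_\lambda(2\pi Z'(\lambda))^{1/2}\prod_\mu(2\pi\tilde Z'(\mu))^{1/2}} .
\end{equation}
The products in the denominator run over all roots. The indices $x,x'$ run over $\bar\lambda^1$ and
$\bar\mu^2$, and
\begin{gather*}
B_0^2=\frac1{2\mathcal D\tilde{\mathcal D}}\,
\frac{\prod_{\lambda\in\bar\lambda^1}|U_1^{++}(\lambda)|}{\prod_{\mu\in\bar\mu^1}|U_1^{++}(\mu)|},\qquad
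\mathcal K_{11}=\frac2{|X_1(x)|}\Im\frac{\nu_1/2+(x-x'+2i)^{-1}}{U_2^+(x)},\\
\mathcal K_{12}=\frac{2\pi a_1(x-x')}{|X_1(x)|},\qquad
\mathcal K_{21}=\frac2{|X_2(x)|}\Im\frac{\nu_1/2+(x-x'+i)^{-1}}{U_1^+(x)},\qquad\mathcal K_{22}=0 .
\end{gather*}
As a check of the normalization, take $L=4$, $\sigma=\,\dn$, $\bar\lambda^1=\{0,1\}$,
$\bar\lambda^2=\{\frac12\}$ and $\bar\mu^1=\{\pm3^{-1/2}\}$. Both \eqref{FF} and the explicit wave
functions give $3/32$.

By \eqref{zhat}, $F$ and $\mathcal K$ continue analytically to a fixed neighbourhood of the segments
$[-q_r-1,q_r+1]$. There $|F'|\le Cb$ and $|\mathcal K|\le e^{Cb}$.

\subsection{A complex deformation}

The functions $F_r$ may cross integers, even in the leading term of $G_\up$. This makes direct
estimates of \eqref{FF} singular. To avoid the problem, we keep
$Z,\tilde Z,F,\mathcal K,B_0$ fixed and move the roots according to $\tilde Z(\mu_I(t))=I+t$. We
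replace $\sin\pi F$ by $\sin\pi(F-t)$, and compute $U_r$, $\mathcal C_r$ and $\mathsf r$ from the
moved roots. Denote the result by $f(t)$.

Fix a small $\delta>0$. The function $f(t)$ is holomorphic for $|t|\le2\delta b$. Indeed, whenever
$\mu(t)=\lambda$, the corresponding column of the determinant vanishes and cancels the simple pole of
$\mathcal C_r$. Also $f(0)=f$, including the case of common roots.

Let $\langle\cdot\rangle$ denote the area average over $|t|\le\delta b$. Put
$z_r^\pm(t)=z_r^\pm\pm t$ and $\theta(t)=\sum z^\pm_r(t)^2$. With $c(\square)$ the content and
$h(\square)$ the hook length of a box, define
\[
R_z(Y)=\prod_{\square\in Y}\frac{z+c(\square)}{h(\square)},\qquad
M(t)=L^{-\theta(t)/2}\prod_{r,\pm}R_{z_r^\pm(t)}(Y_r^\pm).
\]

\begin{prop}\label{P-FF}
Let $\gamma>0$ and $\vk\le L^{-\gamma}$.

{\rm(a)} Uniformly in $\ell$ and $Y$,
\[
|f(t)|\le|M(t)|\,b^{\Re\theta(t)/2}e^{\Omega(t)},\qquad\Omega\ge0,\qquad
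\langle\Omega\rangle\le C_\delta(b^2+d\vk\log L).
\]

{\rm(b)} For fixed $\ell$ there is a function $A(t)$, holomorphic for $|t|<2\delta b$ and independent
of $L$ and $Y$, with the following property. If $|t|\le\delta b$ and $|\Im t|$ is bounded below, then
\[
|f(t)\mp A(t)M(t)|\le C|M(t)|\,(1+d)\,\vk\log L\;e^{Cd\vk\log L}.
\]
The sign does not depend on $t$.
\end{prop}

\begin{proof}
Consider one value of $r$, and let $N=Ln_r$. In the coordinate $Z+(N+1)/2$ the ground state roots are
$1,\dots,N$. After a shift of the quantum numbers, the moved roots are $y_I=I+\varphi(I)$, where
$I\in\mathcal I$. The set $\mathcal I$ is obtained from $\mathcal I_0=\{\nu+1,\dots,N\}$ by means of
$Y^\pm$. By \eqref{zhat},
\begin{equation}\label{varphi}
\varphi^{(k)}=O(b/L^k),\qquad \varphi(N)=z^+(t)+O(\vk),\qquad \varphi(0)=-\nu-z^-(t)+O(\vk).
\end{equation}
Let $\varsigma=\sum\delta_{\mu(t)}-\sum\delta_\lambda$. For $g$ holomorphic near $S_r$,
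\begin{equation}\label{sig}
\varsigma(g)=\int_{S_r}\varphi_\infty g'-\nu g(-q)+O(\vk)=O(b),\qquad
\varphi_\infty=\ell-\nu/2-\Phi^{\nu,\ell}+t .
\end{equation}

Extract the diagonal sines from the determinant, and rewrite $\mathcal C_r$ in the new coordinate. Use
$\sin\pi y_I=\pm\sin\pi(F(\mu_I(t))-t)$ and
$\prod_{j=1}^N(y-j)=\pm\pi^{-1}\Gamma(y)\Gamma(N+1-y)\sin\pi y$. This gives the exact factorization
$f=\pm B\,\mathcal G_1\mathcal G_2\,\Xi\,\fd$, where
\begin{gather}
B=B_0\prod_r(2\pi)^{-\nu_r/2}\exp\Bigl(-\frac12\iint\log\frac{Z_r(x)-Z_r(x')}{L(x-x')}\,
d\varsigma_r\,d\varsigma_r\Bigr),\notag\\
\mathcal G=L^{-\nu/2}\,\Delta(1,\dots,N)\,\Delta(\bar y)\prod_{I\in\mathcal I}
\frac{(1+\varphi'(I))^{1/2}}{\Gamma(y_I)\Gamma(N+1-y_I)},\label{Gdef}\\
\Xi=\frac{\prod_{\bar\lambda^1}2\sin\pi(F_1-t)}{\prod_{\bar\mu^1(t)}2\sin\pi(F_1-t)},\qquad
\fd=\det\Bigl(\delta_{xx'}-\frac{\mathcal K(x,x')\,\mathsf r_{x'}}{2\sin\pi(F(x')-t)}\Bigr).\notag
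\end{gather}
We estimate these factors in turn.

\emph{The factors $B$ and $\mathcal G_r$.} By \eqref{sig} and \eqref{Dlim}, $B=e^{O(b^2)}$. For fixed
$\ell$ it tends to a zero-free limit, with error $O(\vk)$. Appendix~\ref{A-G} shows that
$\mathcal G_1\mathcal G_2$ satisfies (a). It also satisfies (b), with $A$ replaced by a zero-free
multiple of $\prod_{r,\pm}\mathsf G(1-z_r^\pm(t))$. Here $\mathsf G$ is the Barnes function.

\emph{The factor $\Xi$.} Join the roots $\lambda$ and $\mu(t)$ by segments, in order from the right.
Their total length is $O(b)$. Along them the logarithmic derivative of the sine is at most
$Cb\,|\cot\pi(F-t)|$. At a point dividing a segment in a fixed ratio, $F-t$ has $t$-derivative
$-1+O(b/L)$. Since $|\cot|$ is locally integrable in the plane, $\langle\log^+|\Xi|\rangle\le C_\delta b^2$.

For fixed $\ell$ and non-real $t$, formula \eqref{sig} gives
\[
\pm\Xi=\bigl(2\sin\pi\varphi_\infty(-q_1)\bigr)^{\nu_1}
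\exp\Bigl(-\int_{\varphi_\infty(-q_1)}^{\varphi_\infty(q_1)}\pi y\cot\pi y\,dy\Bigr)+O(\vk).
\]
Recall that $\exp\int_0^z\pi y\cot\pi y\,dy=(2\pi)^z\mathsf G(1-z)/\mathsf G(1+z)$. The limit is
therefore a zero-free multiple of $\prod_\pm\mathsf G(1+z_1^\pm(t))/\mathsf G(1-z_1^\pm(t))$.

\emph{The factor $\fd$.} Surround $[-q_r-1,q_r+1]$ by a contour at distance $\eta=c|\Im t|/b$. On and
inside it, $|\sin\pi(F-t)|\ge|\Im t|$. By the residue theorem, $\fd$ is the Fredholm determinant of
$\mathcal K$ on these contours, with the weights
\begin{equation}\label{weights}
\frac{U_1(x)\,dx}{4\pi i\sin\pi(F_1-t)},\qquad\frac{U_2(x)^{-1}\,dx}{4\pi i\sin\pi(F_2-t)} .
\end{equation}
Let $\mathsf m\ge2$ be a bound for these weights. Polynomial approximation of $\mathcal K$ shows that
the $k$-th singular value of the operator is at most $\mathsf m\,e^{Cb-ck}$. Hence
$\log|\fd|\le C(b+\log\mathsf m)^2$.

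To bound $U_1$ and $U_2^{-1}$, pair the root with number $I\in\mathcal I\cap\mathcal I_0$ with the
$I$-th ground state root. Their distance is $O(b/L)$. Pair each particle with the ground state root at
a hole near the same Fermi point. These $d$ distances $s_j$ satisfy $\sum s_j\le C\vk$. A pair
contributes at most $1+|\lambda-\mu|/|x-\text{pole}|$, and the poles are $c/L$ apart. Thus
\[
\log\mathsf m\le Cb\log(2/\eta)+\sum_j\log(1+2s_j/\eta).
\]
Under $\langle\cdot\rangle$ the variable $\eta$ has density at most $C_\delta$. Also
$\int_0^\infty\log^2(1+2s/\eta)\,d\eta=Cs$. The Cauchy--Schwarz inequality gives
$\langle\log^+|\fd|\rangle\le C_\delta(b^2+d\vk)$. This completes (a).

For fixed $\ell$ and $|\Im t|$ bounded below, the contours can be kept fixed. On them, by \eqref{sig},
\begin{equation}\label{Ulim}
U(z)=(z+q)^{-\nu}\exp\Bigl(-\int_{-q}^q\frac{\varphi_\infty(y)\,dy}{z-y}\Bigr)+O(\vk).
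\end{equation}
So $\fd=\fd_\infty(t)+O(\vk)$. We have proved the estimate in (b) for non-real $t$, with
\begin{equation}\label{Amp}
A(t)=(\text{zero-free function})\times\fd_\infty(t)
\prod_\pm\mathsf G(1+z_1^\pm(t))\,\mathsf G(1-z_2^\pm(t)).
\end{equation}
Finally, take $Y=\emptyset$ and apply (a) with $2\delta$ in place of $\delta$. By subharmonicity, the
holomorphic functions $f/M$ are locally bounded in the disc, uniformly in $L$. By Vitali's theorem, $A$
extends holomorphically to the whole disc.
\end{proof}

\subsection{The leading amplitude\label{S-Amp}}

Let $\ell=\ell_\sigma$, and define
\[
\mathcal A_\sigma=|1-e^{i\pi n_\sigma}|^2\,|A(0)|^2 .
\]
By Lemma~\ref{L-dress}(iii), the Barnes functions in \eqref{Amp} do not vanish at $t=0$. The limit in
\eqref{Ulim} behaves as $|z\mp q|^{z^\pm(t)}$ at $\pm q$. By the same lemma, the weights
\eqref{weights} are integrable at the endpoints for small $t$. We can thus shrink the contours onto
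the $S_r$. The jump of $U_r^{\pm1}$ contains a factor $\sin\pi\varphi_\infty$, which cancels the sine
in \eqref{weights}. Letting $t\to0$, we find
\[
\fd_\infty(0)=\det(1-\mathcal K\mathsf w),\qquad
\mathsf w_1=\pm\frac{|U_1(x+i0)|}{2\pi},\qquad\mathsf w_2=\pm\frac1{2\pi|U_2(x+i0)|}.
\]
The signs are constant, and all quantities take their limiting values. After rescaling $S_r$ to
$[-1,1]$, the kernel and the weights (in $L^1$) depend analytically on $(q_1,q_2)$. Hence
$\fd_\infty(0)$ is real-analytic, and it has the same zeros as $\mathcal A_\sigma$.

To see that it is not identically zero, let $q_1=q_2=q\to0$. Then $U_r(z)\to z^{-\nu_r}$ away from
$0$, and
\[
\cZ=1+\frac q\pi\begin{pmatrix}-1&2\\2&0\end{pmatrix}+O(q^2),\qquad
|U_r(x+i0)|=(q-x)^{z_r^+}(q+x)^{z_r^-}(1+o(1)).
\]
For $\sigma=\,\dn$ we have $z_1^\pm\to\pm\frac12$, $z_2^+\to-1$ and $z_2^-\to0$. Both weights tend to
zero in $L^1$, so $\fd_\infty(0)\to1$.

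For $\sigma=\,\up$ we have $z_1^+=-1+q/\pi+O(q^2)$, $z_1^-=O(q^2)$ and $z_2^\pm\to-\frac12$. On
analytic test functions, $\mathsf w_1$ is a point mass at $q$ of size $(1+o(1))/(2q)$, plus $O(q)$.
The weight $\mathsf w_2$ is $O(q^2)$. The determinant is affine in the point mass, and
$\mathcal K_{11}(q,q)\to2$. Hence $|\fd_\infty(0)|\sim1/q$. This proves the statement on the zeros of
$\mathcal A_\sigma$ in Theorem~\ref{T2}.

\section{Calculating the Green function\label{S-G}}

In this section we prove \eqref{main}. We start from the expansion
\[
G_\sigma(x,\tau)=\sum_\Psi|\langle\Psi|c^\dagger_\sigma(0)|\Psi_0\rangle|^2\,
e^{ipx-\tau(Le_0+\cE-E_0)} .
\]
The squared form factors sum to at most $1$. Put $\epsilon=(\log L)^2/\tau$ and $\gamma=\alpha/2$, so
that $\epsilon\le L^{-\gamma}$ and $\epsilon L\to\infty$. By Theorem~\ref{T1}, all states other than
those with labels $\vk\le\epsilon$ contribute $O(e^{-c\log^2L})$ in total.

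The remaining terms are summed with the normalization identity of the $z$-measures \cite{KOV}. Its use
for form factors goes back to \cite{KKMST}. It states that
\begin{equation}\label{zsum}
\sum_Y|R_z(Y)|^2y^{|Y|}=(1-y)^{-|z|^2},\qquad z\in\C,\quad|y|<1 .
\end{equation}

\subsection{A bound for every $\ell$}

Let $\varrho=\delta b$ and $\theta=\theta(\nu_\sigma,\ell)$. Subharmonicity gives
$\log|f(0)|\le\langle\log|f|\rangle$. We have $\langle\Re\theta(t)\rangle=\theta$, and
$\langle\log|y\pm t|\rangle\le\log|y+i\varrho|$ for real $y$.

In a diagram with $d'$ diagonal boxes, at least $d'-|z|-1$ boxes satisfy $|z+c(\square)|\le\frac12$.
Therefore
\[
|R_{z+2i\varrho}(Y)|^2\ge e^{c_\delta(d'-|z|-1)}|R_{z+i\varrho}(Y)|^2 .
\]
Since $\vk\log L\to0$, this gain absorbs the factors $(1+d)^2e^{Cd\vk\log L}$.
Proposition~\ref{P-FF}(a) now yields
\[
|f|^2\le e^{C_\delta b^2}(b/L)^\theta\prod_{r,\pm}|R_{z_r^\pm+2i\varrho}(Y^\pm_r)|^2 .
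\]
Apply \eqref{zsum} with $y=1-b/(\epsilon L)$. Since $b^2\le\epsilon L$, we have $y\ge\frac12$, and
$y^{-|Y|}\le e^{2b}$ for $|Y|\le\epsilon L$. Hence
\begin{equation}\label{sector}
\sum_{Y:\ \vk\le\epsilon}|f|^2\le e^{C_\delta b^2}\,\epsilon^{\theta}\,L^{16\delta^2b^2}.
\end{equation}

By Lemma~\ref{L-dress}, $\theta\ge\theta_\sigma+cb^2$ for $\ell\ne\pm\ell_\sigma$. Choose $\delta$ so
that $16\delta^2<c\gamma/2$. Then the sum of \eqref{sector} over all these $\ell$ is
$O(\tau^{-\theta_\sigma}L^{-c'})$ for some $c'>0$.

\subsection{The leading terms}

Let $\ell=\ell_\sigma$. The holomorphic function $f\mp AM$ is bounded by $C|M|e^\Omega$ on the whole
disc. On the set $|\Im t|\ge\varrho/2$, Proposition~\ref{P-FF}(b) supplies the additional factor
$\vk\log L$. This set occupies more than a third of the disc, and $(\vk\log L)^{1/3}\le L^{-\gamma/4}$.
Averaging the logarithm and summing as above, we get
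\[
\sum_{Y:\ \vk\le\epsilon}|f(0)\mp A(0)M(0)|^2\le
C\epsilon^{\theta_\sigma}L^{16\delta^2b^2-\gamma/2}.
\]
By \eqref{zsum}, the corresponding sum of $M(0)^2$ is $O(\epsilon^{\theta_\sigma})$. For small
$\delta$, the Cauchy--Schwarz inequality thus allows us to replace $|f|^2$ by $|A(0)|^2M(0)^2$. The
total error is $O(\tau^{-\theta_\sigma}L^{-c})$.

Within the same error we can replace $|1-e^{ip}|$ by $|1-e^{i\pi n_\sigma}|$. We can also drop the
remainder in \eqref{tower}, because $\tau\epsilon^2\le L^{-c}$, and then remove the restriction on
$Y$. The first two terms of \eqref{mom} add up to $\pi n_\sigma$ modulo $2\pi$. We are left with
\[
\mathcal A_\sigma e^{i\pi n_\sigma x}\prod_{r,\pm}L^{-(z_r^\pm)^2}\sum_YR_{z_r^\pm}(Y)^2
\exp\Bigl[-\frac{2\pi}L(\sv_r\tau\mp ix)\Bigl(\frac{(z_r^\pm)^2}2+|Y|\Bigr)\Bigr].
\]
By \eqref{zsum}, this equals $\mathcal A_\sigma$ times the expression in square brackets in
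\eqref{main}. Reflection of the chain exchanges $\ell_\sigma$ with $-\ell_\sigma$ and reverses the
momentum. The contribution of $-\ell_\sigma$ is therefore the complex conjugate. This proves
Theorem~\ref{T2}. \qed

\section*{Conclusion}

We have determined all low-lying eigenvectors of the supersymmetric $t$--$J$ chain in a magnetic
field, and derived the scaling limit of its electron Green function from the determinant formulas of
\cite{H1,H2}. Conformal invariance of this limit is a consequence of the calculation.

Several questions remain open. We have not excluded that $\mathcal A_\sigma$ vanishes on some curves
in the density triangle. On such curves \eqref{main} would give only an upper bound. Our estimates
cover every scale $\tau\ge L^\alpha$ up to the size of the chain, but not the limit $L\to\infty$ at
fixed $\tau$. Equal-time and real-time correlations require information about high-energy states.
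Finally, zero magnetic field corresponds to $q_1=\infty$. Logarithmic corrections to \eqref{tower} are
expected there, and our constants are not uniform.

\appendix

\section{Linear integral equations\label{A-D}}

Here we prove Lemma~\ref{L-dress}. Let $s(x)=1/(4\cosh\frac{\pi x}2)$ and $\tilde s=a_1*s$. Both
functions are positive, even, decreasing on $x>0$, and have integral $\frac12$.

Let $(S,S')$ be $(S_1,S_2^c)$ or $(S_2^c,S_1)$. Consider continuous functions with limits at infinity
such that
\begin{equation}\label{fg}
f=f_0-a_1*(1_{S'}g),\qquad g=g_0+a_1*(1_Sf).
\end{equation}
Write $1_{S'}g=g-1_{S'^c}g$ in the first equation and substitute the second. This gives
\begin{equation}\label{fpos}
f=f_1+\tilde s*(1_{S^c}f)+s*(1_{S'^c}g),\qquad f_1=(1+a_2*)^{-1}(f_0-a_1*g_0).
\end{equation}
The kernels in \eqref{fpos} and in the equation for $g$ are positive. At each finite point their total
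mass is less than one. We thus have a maximum principle: if $f_1$, $g_0$ and the limits at infinity are
non-negative, then $f\ge f_1$ and $g\ge g_0$. For odd functions the same statement holds on $x>0$,
because the kernels are even and decreasing.

(i) The pairs $\rho$, $\ve'$ and $\zeta^\ell$ solve \eqref{fg} with $S=S_1$. The corresponding data
$(f_1,g_0)$ are $(s,0)$, $(-4\pi s',0)$ and $(\ell_1/2,\ell_2)$. This proves (i). It also gives
\begin{equation}\label{rhos}
\rho_1=s*\bigl(\delta_0+a_1*(1_{S_1^c}\rho_1)+1_{S_2}\rho_2\bigr).
\end{equation}

(ii) Write $\zeta^{(1,0)}=(A_1,A_2)$ and $\zeta^{(-1,1)}=(-B_1,B_2)$. The pairs $(A_1,A_2)$ and
$(A_1-B_1,A_2+B_2)$ solve \eqref{fg} with $S=S_1$ and $(f_0,g_0)=(1,0)$ and $(1,1)$ respectively. The
pairs $(B_2,B_1)$ and $(B_2-A_2,A_1+B_1)$ solve the same equations with $S=S_2^c$. Hence
\begin{equation}\label{AB}
\tfrac12<A_1,B_2<1,\qquad0<B_1<A_1,\qquad0<A_2<B_2 .
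\end{equation}
Below, $A_r$ and $B_r$ denote the values at $q_r$. Then $\det\cZ=A_1B_2+A_2B_1>0$.

Differentiating \eqref{dress} and pairing with $\zeta$ gives
$\partial n_{r'}/\partial q_r=2\rho_r(q_r)\cZ_{rr'}$. So the map in (ii) is a local diffeomorphism.
Further, $n_\dn=\int_{S_2^c}\rho_2$, $n_\up-n_\dn=\int_{S_1^c}\rho_1$ and $\rho_r\le a_r$. The map is
therefore proper as a map into the triangle. Hence it is a covering, and so a diffeomorphism.

(iii) Let $A=(A_1,A_2)$ and $B=(-B_1,B_2)$. By \eqref{AB}, the four scalar products $A\cdot(A\pm B)$
and $B\cdot(B\pm A)$ are positive. Two of them are sums of positive terms. For the other two use
$A_2(B_2-A_2)<\frac14<A_1^2$ and $B_1(A_1-B_1)<\frac14<B_2^2$. Thus $m=|A\cdot B|$ is smaller than
both $|A|^2$ and $|B|^2$, and
\[
|jA+kB|^2=(|A|^2-m)j^2+(|B|^2-m)k^2+m(j\pm k)^2 .
\]
We have $2\cZ\ell=jA+kB$, where $(j,k)$ is (odd, even) for $\sigma=\,\up$ and (even, odd) for
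$\sigma=\,\dn$. Since $\theta=\frac12|(\cZ^T)^{-1}\nu|^2+2|\cZ\ell|^2$, the minimum is attained exactly
at $\pm\ell_\sigma$.

By \eqref{z}, the values at $\ell_\dn$ and at $\ell_\up$ are, respectively,
\begin{align*}
2z_1^\pm&=A_2/\det\cZ\pm B_1,& 2z_2^\pm&=-A_1/\det\cZ\mp B_2,\\
2z_1^\pm&=-B_2/\det\cZ\mp A_1,& 2z_2^\pm&=-B_1/\det\cZ\mp A_2 .
\end{align*}
It remains to show that $\det\cZ\ge B_2$. Let $\zeta=\zeta^{(1,0)}-(A_2/B_2)\zeta^{(-1,1)}$. Then
$\zeta_2(q_2)=0$, $\zeta_1(q_1)=\det\cZ/B_2>0$, and $\zeta_1=1-a_1*(1_{S_2^c}\zeta_2)$. The odd pair
$(-\zeta_2',\zeta_1')$ solves \eqref{fg} with $S=S_2^c$, $g_0=0$ and
$f_1=\zeta_1(q_1)(s(x-q_1)-s(x+q_1))$. By the maximum principle, $\zeta_2$ decreases on $x>0$. Hence
$\zeta_2\le0$ on $S_2^c$, and $\zeta_1\ge1$. \qed

\section{Products of Gamma functions\label{A-G}}

Here we estimate \eqref{Gdef} under the conditions \eqref{varphi}. Let $\varphi[I,J]$ be the divided
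difference, with $\varphi[I,I]=\varphi'(I)$. Then
\begin{equation}\label{vand}
\Delta(\bar y)\prod_I(1+\varphi'(I))^{1/2}
=\Delta(\mathcal I)\exp\Bigl(\frac12\sum_{I,J\in\mathcal I}\log(1+\varphi[I,J])\Bigr).
\end{equation}
Let $\mathcal G^0$ be \eqref{Gdef} with $\mathcal I$ replaced by $\mathcal I_0$ and with the same
$\varphi$.

\subsection{The filled interval}

With $\psi=\Gamma'/\Gamma$, put
\[
e_j(y)=\frac{\Gamma(j)e^{y\psi(j)}}{\Gamma(j+y)}=\prod_{k\ge j}\Bigl(1+\frac yk\Bigr)e^{-y/k}.
\]
For $\nu=0,1$, with indices in $\mathcal I_0$, one has
\begin{gather*}
\Delta(1,\dots,N)\Delta(\mathcal I_0)=\prod_I\Gamma(I)\Gamma(N+1-I),\\
\frac12\sum_{I\ne J}\varphi[I,J]=\sum_I\varphi(I)\bigl(\psi(I-\nu)-\psi(N+1-I)\bigr).
\end{gather*}
Therefore
\begin{multline*}
\mathcal G^0=L^{-\nu/2}\exp\Bigl(-\nu\sum_{I\ge2}\frac{\varphi(I)}{I-1}\Bigr)
\prod_Ie_I(\varphi(I))\,e_{N+1-I}(-\varphi(I))\\
\times\exp\Bigl(\frac12\sum_I\varphi'(I)
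+\frac12\sum_{I,J}\bigl(\log(1+\varphi[I,J])-\varphi[I,J]\bigr)\Bigr).
\end{multline*}
The last exponent is $O(b^2)$. Let $|y|=O(b)$. For $j\ge Cb$ we have
$\log e_j(y)=-y^2/(2j)+O(b^3/j^2)$. For $j<Cb$ we have $\log|e_j(y)|\le Cb(1+\log(Cb/j))$. Summing these
estimates and using \eqref{varphi} and $\vk\log L\le1$, we get
\[
|\mathcal G^0|\le e^{Cb^2}(b/L)^{\frac12\Re(z^+(t)^2+z^-(t)^2)} .
\]

Now fix $\ell$ and let $|\Im t|$ be bounded below. As a function of $I/L$, $\varphi$ is within
$O(\vk)$ of its limit, together with its derivatives. Multiply each $e_j(y)$ by $e^{y^2/2j}$. The
resulting product converges, with error $O(\vk\log L)$, to
\[
\prod_{j>\nu}e_j(-\nu-z^-(t))\,e^{(\nu+z^-(t))^2/2j}\;\prod_{j\ge1}e_j(-z^+(t))\,e^{z^+(t)^2/2j}.
\]
This entire function has the same zeros as $\prod_\pm\mathsf G(1-z^\pm(t))$. After subtraction of their
logarithmic endpoint terms, the remaining sums are Riemann sums of smooth functions. Hence
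$L^{(z^+(t)^2+z^-(t)^2)/2}\mathcal G^0$ equals a zero-free multiple of $\prod_\pm\mathsf G(1-z^\pm(t))$,
up to $O(\vk\log L)$.

\subsection{Particles and holes}

Adding one box changes the exponent in \eqref{vand} by $O(b/L)$. The hook-content formula gives
\[
\frac{\Delta(\mathcal I)}{\Delta(\mathcal I_0)}
=e^{O(\vk^2)}\prod_\pm\prod_{\square\in Y^\pm}\frac{N-\nu+c(\square)}{h(\square)},
\]
where the first factor accounts for the interaction of the two ends. Let
$\mathsf g(y)=1/(\Gamma(y)\Gamma(N+1-y))$. The Gamma functions in $\mathcal G/\mathcal G^0$ give the
product of $\mathsf g(y_I)$ over the particles, divided by the same product over the holes.

Suppose first that $\varphi$ equals $z^+(t)$ near the right end and $-\nu-z^-(t)$ near the left end.
Since $\mathsf g(y+1)/\mathsf g(y)=(N-y)/y$, each box then contributes
$-(z^\pm(t)+c(\square))/(N+c(\square)+O(b))$. Altogether we obtain
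$\pm e^{O(b\vk)}\prod_\pm R_{z^\pm(t)}(Y^\pm)$.

For a particle or a hole at distance $j$ from its end, the true $\varphi$ differs from this constant by
$O(\vk+bj/L)$. These differences add up to $O((d+b)\vk)$. Moreover,
\[
|\mathsf g'/\mathsf g|(y)\le C\bigl(\log L+1/{\rm dist}(y,\Z)\bigr).
\]
At each intermediate point, $y$ depends on $t$ with derivative $1+O(b/L)$. So the average of the right
side over the disc is at most $C_\delta\log L$. We conclude that
\[
\mathcal G=\pm\mathcal G^0e^{\mathcal R}\prod_\pm R_{z^\pm(t)}(Y^\pm),\qquad
\langle|\Re\mathcal R|\rangle\le C_\delta(b+d)\vk\log L .
\]
If $\ell$ is fixed and $|\Im t|$ is bounded below, then $|\mathcal R|\le C(1+d)\vk\log L$ pointwise.
These are the estimates used in Proposition~\ref{P-FF}.

\end{document}
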